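\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\tt i}}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\Sg}{\mathcal S}
\newcommand{\bA}{\mathbf A}
\newcommand{\bH}{\mathbf H}
\newcommand{\bR}{\mathbf R}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\hX}{\widehat X}
\newcommand{\HH}{\mathrm{HH}_\bullet}
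\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Td}{\mathrm{Td}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\inn}{\mathsf{in}}
\newcommand{\out}{\mathsf{out}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[Dubrovin type conjecture for torus quotients]{Dubrovin type conjecture for torus quotients of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sanda and Shamoto conjectured that the Stokes decomposition of the quantum connection of a Fano manifold comes, through the Gamma class, from a semiorthogonal decomposition of its derived category. They proved this for complete intersections of index at least two in projective spaces. We prove it for every Fano manifold which is the anticanonical quotient of an affine complete intersection by a torus. The degrees of the equations need not be nef, the ambient toric variety may be singular, and the statement concerns the whole cohomology. In particular, the conjecture holds for every Fano manifold whose Cox ring is a complete intersection.
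\end{abstract}
\maketitle

\section{Introduction}
This paper extends the main theorem of Sanda and Shamoto \cite{SS} from projective spaces to toric varieties. Their conjecture and the known cases are recalled in \S\ref{s:conj} and \S\ref{s:known}. The result is stated in \S\ref{s:main}, and the method is described in \S\ref{s:method}.

\subsection{Dubrovin type conjecture}\label{s:conj}
Let $X$ be a Fano manifold and let $H^\bullet(X)$ be its complex cohomology, odd degrees included. Write $\mu$ for the grading operator and $\rho$ for the cup product with $c_1(X)$. The fundamental solution at $z=\infty$ of the quantum connection
\[
\nabla=d-\big(z^{-1}(c_1(X)*_0)-\mu\big)\,dz/z
\]
attaches a flat section $y_\alpha$ to each $\alpha\in H^\bullet(X)$. By a theorem of Chen \cite[Theorem 1.3]{Chen}, $\nabla$ is of exponential type at $z=0$ for every Fano manifold.

Fix $\varphi_\circ\in\R$ such that the distinct eigenvalues $\zeta_1,\dots,\zeta_M$ of $-c_1(X)*_0$ can be numbered with $\im(e^{-\ii\varphi_\circ}\zeta_j)$ strictly increasing. Let $A_j$ be the space of those $\alpha$ for which $e^{-\zeta_j/z}y_\alpha$ has moderate growth as $z\to0$ in a sector $|\arg z-\varphi_\circ|<\pi/2+\varepsilon$. Then $H^\bullet(X)=\bigoplus_jA_j$, and this is the decomposition underlying the A-mutation system \cite[Lemma 3.6]{SS}.

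An admissible subcategory $\A\subset D^b(X)$ determines a subspace $\HH(\A)\subset H^\bullet(X)$, the image of the cohomological Fourier--Mukai transform of a projection onto $\A$. Put $\Gamma(\alpha)=\hat\Gamma_X\alpha/\sqrt{\Td_X}$, where $\hat\Gamma_X$ is the Gamma class. As in \cite{SS}, Chern roots are multiplied by $2\pi\ii$ in $\Ch$ and $\Td$. In view of Chen's theorem, the Dubrovin type conjecture reads as follows.

\begin{conjecture}[{\cite[Definition 5.2]{SS}}]\label{conj}
There is a semiorthogonal decomposition $D^b(X)=\langle\A_1,\dots,\A_M\rangle$ with $\Gamma(\HH(\A_j))=A_j$ for all $j$.
\end{conjecture}

\subsection{Known cases}\label{s:known}
Sanda and Shamoto proved Conjecture \ref{conj} for complete intersections of index at least two in projective spaces \cite[Theorem 7.9]{SS}, and noted that their argument applies to index one in odd dimension. Ke \cite{Ke} computed the eigenvalue needed for index one in even dimension. In these examples all components but one are generated by line bundles, and the last one is determined by orthogonality.

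In the semisimple case the conjecture follows from Gamma conjecture II \cite{GGI}. The latter has been proved, among other cases, for Grassmannians \cite{GGI}, toric Fano manifolds \cite{FZ}, quadrics \cite{HK} and del Pezzo surfaces \cite{HKLS}; see \cite{HKLSo} for Milnor hypersurfaces. Iritani \cite{Ir} related Stokes structures to Orlov type decompositions of $K$-groups for birational morphisms of weak Fano toric stacks.

\subsection{The main theorem}\label{s:main}
Let a torus $K$ act on $V=\C^n$ with weights $D_1,\dots,D_n$ lying in an open half-space. Let $f_1,\dots,f_\ell$ be homogeneous polynomials whose degrees are characters $L_1,\dots,L_\ell$ of $K$, and let $\hX\subset V$ be their zero scheme. Put
\[
\kappa=D_1+\dots+D_n-L_1-\dots-L_\ell .
\]
We assume the following.
\begin{enumerate}
\item[(a)] $\hX$ is reduced and irreducible of codimension $\ell$.
\item[(b)] The $\kappa$-semistable locus $\hX^{ss}$ is non-empty and smooth, and $K$ acts freely on it.
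\end{enumerate}
Then $X=\hX^{ss}/K$ is a Fano manifold with $c_1(X)=\kappa$.

\begin{theorem}\label{main}
The Fano manifold $X$ satisfies Conjecture \ref{conj}.
\end{theorem}

\begin{corollary}\label{cor}
Conjecture \ref{conj} holds for the following Fano manifolds.
\begin{enumerate}
\item Those whose Cox ring is a complete intersection. This includes all Fano manifolds with a torus action of complexity one.
\item Complete intersections of any index which lie in the smooth locus of a well-formed weighted projective space.
\item Complete intersections of nef divisors $L_1,\dots,L_\ell$ in a smooth projective toric variety $Y$ such that $-K_Y-\sum L_j$ is ample.
\end{enumerate}
\end{corollary}

The conjecture for arbitrary Fano manifolds remains open. Our proof uses that $K$ is a torus and that the quotient is taken with respect to $\kappa$.

\subsection{The method}\label{s:method}
In this generality several eigenvalues can be multiple, and the non-ambient cohomology can be spread over several of them. We therefore work on the toric stack $Z$ with weights $D_i$ and $-L_j$. It carries a function $W$ whose critical locus has $X$ as a connected component.

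First we decompose the derived category of $Z$ along a minimal model program, and estimate an equivariant hypergeometric series on each component. Decompositions of this kind go back to Kawamata \cite{Ka}; we use their description by windows \cite{HL,BFK}. The picture behind the estimates is the study of hemisphere partition functions by Hori--Romo \cite{HR} and Clingempeel--Le Floch--Romo \cite{CLR}; see also \cite{AL}.

Next we regard both the series and the projection functors as correspondences on $Z$. Correspondences act faithfully on equivariant cohomology, a principle familiar from the theory of sheaves on toric varieties \cite{BL}. They also act on the vanishing cohomology of $W$, which contains all of $H^\bullet(X)$. This transfers the estimates to $X$.

Finally we show that the resulting operator on $H^\bullet(X)$ computes the quantum connection. We adapt the insertions at base points of Ciocan-Fontanine and Kim \cite{CK2} to Borel--Moore classes on $\hX$, and apply Zhou's wall-crossing theorem \cite{Zh}.

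\subsection{Plan of the paper}
In \S2 we reduce the conjecture to a statement on one ray at one parameter, and recall windows. The estimates are proved in \S3 and correspondences are studied in \S4. The derived category of $X$ is treated in \S5, and its quantum connection in \S6. We prove Theorem \ref{main} in \S7 and Corollary \ref{cor} in \S8.

\section{Preliminary}
\subsection{Growth filtrations}
In this subsection $X$ is any Fano manifold. For $t\in H^2(X)$ put $q^d=e^{t\cdot d}$ and
\begin{gather*}
L(q,z)\alpha=\alpha+\sum_{d\ne0}q^d\,\ev_{2*}\Big(\frac{\ev_1^*\alpha}{-z-\psi_1}\cap[\overline M_{0,2}(X,d)]^{\rm vir}\Big),\\
y_\alpha(t,z)=L(q,z)z^{-\mu}e^{-t}z^\rho\alpha .
\end{gather*}
At $t=0$ this is the flat section of \S\ref{s:conj}. We use the standard identities (see \cite[\S2]{GGI})
\begin{equation}\label{ode}
z\partial_zy_\alpha=(z^{-1}c_1(X)*_t-\mu)y_\alpha,\quad z\partial_vy_\alpha=-v*_ty_\alpha,\quad L(q,-z)^*L(q,z)=\id,
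\end{equation}
where $v\in H^2(X)$ and the adjoint is taken for the Poincar\'e pairing $(\cdot,\cdot)_X$. The pairing $(y_\alpha(t,e^{-\pi\ii}z),y_\beta(t,z))_X$ is a constant multiple of the non-degenerate pairing $[\alpha,\beta)_X$ of \cite{SS}. It vanishes on $\Gamma(\HH(\A))\times\Gamma(\HH(\A'))$ if $\mathrm{Hom}(\A,\A')=0$.

We call the eigenvalues $\zeta$ of $-c_1(X)*_t$ the \emph{exponents} at $t$, and $\re(e^{-\ii\varphi}\zeta)$ their \emph{heights} in the direction $\varphi\in\R$. Define a flag in $H^\bullet(X)$ by
\[
F_a(t,\varphi)=\Big\{\alpha\ \Big|\ \limsup_{z\to0,\ \arg z=\varphi}|z|\log\|y_\alpha(t,z)\|\le a\Big\}\qquad(a\in\R).
\]

\begin{lemma}\label{perron}
\begin{enumerate}
\item The dimension of $F_a(t,\varphi)$ is the number of exponents of height at most $a$, counted with multiplicity.
\item Every member of the flag at $(t,\varphi)$ belongs to the flags at all nearby points.
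\end{enumerate}
\end{lemma}
\begin{proof}
In the variable $1/|z|$, the coefficient matrix of the first equation of \eqref{ode} tends to $-e^{-\ii\varphi}c_1(X)*_t$. So (1) is Perron's theorem on asymptotically constant linear systems \cite[Chapter X, \S11]{Ha}. By \eqref{ode} and Gronwall's inequality, moving $(t,\varphi)$ by a distance $\varepsilon$ changes the upper limit by $O(\varepsilon)$, uniformly in $\alpha\neq0$. Hence $F_a$ is locally constant when $a$ is not a height, which gives (2).
\end{proof}

\begin{definition}
The pair $(t,\varphi)$ is \emph{good} if its flag is obtained by applying $\Gamma\circ\HH$ to a chain of admissible subcategories of $D^b(X)$. It is \emph{separated} if distinct exponents have distinct heights.
\end{definition}

Any set of components of a semiorthogonal decomposition of $D^b(X)$ generates an admissible subcategory, and $\HH$ is additive. Hence $(t,\varphi)$ is good as soon as each $F_a(t,\varphi)$ is a sum of spaces $\Gamma(\HH(\A_j))$ for one semiorthogonal decomposition $\{\A_j\}$.

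\begin{lemma}\label{rotate}
Let $(t,\varphi)$ be good and separated, and let $\zeta_1,\dots,\zeta_M$ be the distinct exponents in order of increasing height. There is a semiorthogonal decomposition $\langle\A_1,\dots,\A_M\rangle$ of $D^b(X)$ with
\begin{equation}\label{sector}
\Gamma(\HH(\A_j))=\bigcap_{\varphi-\pi\le\psi\le\varphi}F_{\re(e^{-\ii\psi}\zeta_j)}(t,\psi).
\end{equation}
Moreover $(t,\psi)$ is good for every $\psi\in\R$.
\end{lemma}
\begin{proof}
Let $a_j$ be the height of $\zeta_j$. The chain gives a decomposition such that $F_{a_j}(t,\varphi)=V_1\oplus\dots\oplus V_j$, where $V_j=\Gamma(\HH(\A_j))$. A constant which decays is zero, so $F_{-a_j}(t,\varphi-\pi)$ is left orthogonal to $V_1\oplus\dots\oplus V_{j-1}$. By dimension it equals $V_j\oplus\dots\oplus V_M$. Thus the two extreme values of $\psi$ in \eqref{sector} cut out $V_j$.

The flags are constant near these two directions. Apply the Phragm\'en--Lindel\"of theorem to $e^{-\zeta_j/z}y_\alpha$, $\alpha\in V_j$, on sectors of opening slightly less than $\pi$. This proves \eqref{sector}. By Lemma \ref{perron}(1), each $F_a(t,\psi)$ with $\varphi-\pi\le\psi\le\varphi$ is then a sum of some of the $V_j$. Repeating the argument, $(t,\psi)$ is good for all $\psi\le\varphi$. Finally, changing $\psi$ by $2\pi$ transforms the flag by $e^{\pm2\pi\ii\rho}$ and a parity sign. This corresponds to tensoring with $\omega_X^{\mp1}$ and preserves goodness.
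\end{proof}

\begin{proposition}\label{criterion}
Let $\mathfrak t\subset H^2(X)$ be a linear subspace, and let $\mathfrak t^\circ\subset\mathfrak t$ be the locus where the number of distinct exponents is maximal. If $(t,0)$ is good and separated for some $t\in\mathfrak t^\circ$, then $X$ satisfies Conjecture \ref{conj}.
\end{proposition}
\begin{proof}
Consider the set of $t\in\mathfrak t$ at which all directions are good. It is closed by Lemma \ref{perron}(2). Near a separated pair with $t\in\mathfrak t^\circ$ the flag has constant length, so it is constant. By Lemma \ref{rotate}, our set therefore meets $\mathfrak t^\circ$ in a non-empty open subset. Since $\mathfrak t^\circ$ is connected and dense, the set is all of $\mathfrak t$.

Apply Lemma \ref{rotate} to $(0,\varphi_\circ+\pi/2)$. By \eqref{sector} we have $A_j\subset\Gamma(\HH(\A_j))$. Both families are direct sum decompositions of $H^\bullet(X)$, so they coincide.
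\end{proof}

\subsection{Toric stacks and windows}\label{s:windows}
Fix $\T=(\C^*)^N$. A \emph{weight system} consists of a torus $K$, with cocharacter lattice $\Lambda$, and characters $w_i\in\Lambda^\vee$ indexed by a subset of $\{1,\dots,N\}$. Put $\kappa=\sum w_i$. The group $K\times\T$ acts on the corresponding coordinate subspace $U\subset\C^N$. For $\theta\in\Lambda_\R^\vee$ let $U_\theta$ be the set of $x\in U$ such that $\theta$ lies in the cone spanned by the $w_i$ with $x_i\ne0$.

We call $\theta$ \emph{generic} if $\theta\cdot d\neq0$ for all $0\ne d\in\Lambda$. In this case put
\[
Z_\theta=[U_\theta/K],\qquad \D_\theta=D^b([U_\theta/(K\times\T)]).
\]
The fixed points of $Z_\theta$ are indexed by the set $\B(\theta)$ of those $I$ for which $(w_i)_{i\in I}$ is a basis of $\Lambda^\vee_\R$ whose cone contains $\theta$.

A semiorthogonal decomposition of $\D_\theta$ is \emph{linear} if its components are stable under twists by characters of $\T$. Zero components are allowed. An endofunctor of $\D_\theta$ is \emph{elementary} if it is a composite of twists by characters of $K$ and projections of linear decompositions.

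A \emph{wall} is a hyperplane $\lambda^\perp$ spanned by weights, with $\lambda\in\Lambda$ primitive. Put
\[
a_i=w_i\cdot\lambda,\qquad d_\pm=\sum_{\pm a_i>0}|a_i|,\qquad r=\kappa\cdot\lambda=d_+-d_-,
\]
and assume $r>0$. Choose a splitting $\Lambda=\Z\lambda\oplus\Lambda'$, and let $\chi$ be the character with $\chi\cdot\lambda=1$ and $\chi|_{\Lambda'}=0$. The $w_i$ with $a_i=0$ form a weight system for $\Lambda'$, with sum $\kappa'$. Let $\theta_0\in\lambda^\perp$ be generic for this system, with category $\D'$ and set of bases $\B'$. Let $\theta_\pm$ be generic points near $\theta_0$ with $\pm\theta_\pm\cdot\lambda>0$. Then
\begin{equation}\label{bases}
\B(\theta_\pm)=\B_0\sqcup\{J\cup\{i\}\mid J\in\B',\ \pm a_i>0\},
\end{equation}
where $\B_0$ is the set of bases whose open cone contains $\theta_0$.

For an interval $\mathsf I\subset\Z$, let $\G(\mathsf I)\subset D^b([U_{\theta_0}/(K\times\T)])$ consist of the complexes whose derived restriction to the $\lambda$-fixed locus has weights in $\mathsf I$. For $k\in\Z$ and $G\in\D'$, let $\iota_k(G)$ be the pull-back of $G\otimes\chi^k$ to $\{x\in U_{\theta_0}\mid x_i=0\text{ if }a_i<0\}$, pushed forward to $U_{\theta_0}$. It lies in $\G([k,k+d_-])$.

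\begin{theorem}[{\cite{HL,BFK}; see \cite[\S2]{HS}}]\label{window}
The functors $\iota_k$ are fully faithful. If $|\mathsf I|=d_\pm$, then restriction is an equivalence $\G(\mathsf I)\simeq\D_{\theta_\pm}$. If $[k,k+d_-]\subset\mathsf I$ contains an endpoint $e$ of $\mathsf I$, then $\G(\mathsf I\setminus\{e\})$ and $\iota_k\D'$, in a suitable order, form a semiorthogonal decomposition of $\G(\mathsf I)$.
\end{theorem}

Hence intervals $\mathsf I_-\subset\mathsf I_+$ with $|\mathsf I_\pm|=d_\pm$ give a linear decomposition of $\D_{\theta_+}$. Its components are $\G(\mathsf I_-)\simeq\D_{\theta_-}$ and the $r$ categories $\iota_k\D'$ with $[k,k+d_-]\subset\mathsf I_+$.

\begin{lemma}\label{elementary}
Any two of the resulting embeddings of $\D_{\theta_-}$ into $\D_{\theta_+}$ differ by an elementary functor, and every elementary functor of $\D_{\theta_-}$ extends along such an embedding to one of $\D_{\theta_+}$. The same holds for $\D'$.
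\end{lemma}
\begin{proof}
The lifts of an object of $\D_{\theta_-}$ to two adjacent windows are sent to each other by projections of the two decompositions of $\G([k,k+d_-])$. Twisting by a character translates the window. We also have $\iota_{k+1}=\iota_k\otimes\chi$, and $\iota_k$ commutes with twists by characters trivial on $\lambda$. Projections extend by refining the decomposition of $\D_{\theta_+}$.
\end{proof}

\section{Residue sums and semiorthogonal decompositions}
\subsection{Residue sums}
Fix a weight system and a generic $\theta$. For $\sigma\in\Lambda_\C$ put $\delta_i(\sigma)=w_i\cdot\sigma+m_i$. The parameter $m$ ranges over the compact torus $\mathsf M=\{|m_i|=\varepsilon^i\}\subset\C^N$. Here $\varepsilon>0$ is so small that $0<|\sum n_im_i|<1$ on $\mathsf M$ for each primitive relation $\sum n_iw_i=0$ of minimal support. This condition passes to the weight systems of walls.

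A \emph{pole} is a pair $(I,\sigma)$ with $I\in\B(\theta)$ and $\delta_i(\sigma)=-n_i\in\Z_{\le0}$ for $i\in I$. At a pole, the other $\delta_i(\sigma)$ stay at a fixed positive distance from $\Z$. Put
\[
\mathsf r_I(\sigma)=\frac1{|\det(w_i)_{i\in I}|}\prod_{i\in I}\frac{(-1)^{n_i}}{n_i!}\prod_{i\notin I}\Gamma(\delta_i(\sigma)).
\]
Let $x_I\in U$ have coordinates $1$ on $I$ and $0$ elsewhere. It is fixed by $(e^{2\pi\ii\sigma},e^{2\pi\ii m})\in K\times\T$. For $F\in\D_\theta$, let $\tr_F(I,\sigma)$ be the supertrace of this element on the derived fibre of $F$ at $x_I$.

Two limits occur. A parameter $Q$ runs through a sequence tending to $\infty$, and for each fixed $Q$ we let $z\to+0$. The symbols $O$ and $o$ refer to $Q\to\infty$ unless they involve $z$, and $c,C$ denote positive constants independent of $Q$ and $z$. We write $P\lesssim P'$ if $|P|\le B(z^{-1}+|\sigma|)^B|P'|$ for small $z$ and all $m\in\mathsf M$, where $B$ may depend on $Q$. The term $|\sigma|$ is omitted when there is no free variable $\sigma$.

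\begin{definition}
Let $b\in\Lambda_\C^\vee$ satisfy $\im b\cdot d\notin\pi\Q$ for all $0\ne d\in\Lambda$. A \emph{phase} of type $(\theta,b)$ is a sequence, indexed by $Q$, of radii $R$ and holomorphic functions $\Phi$ on $\{p\in\Lambda_\C\mid|p|\le R\}$ such that, uniformly,
\[
d\Phi+\kappa\log R=\theta\log Q+b+o(1).
\]
An \emph{amplitude} for $\Phi$ is a function $g(\sigma)$, depending also on $z$ and $m$, which is holomorphic for $|z\sigma|\le R$ and satisfies $g\lesssim e^{\Phi(z\sigma)/z}$. We put
\begin{equation}\label{sum}
\Sigma(F,g)=\sum_{(I,\sigma),\ |z\sigma|\le R}\mathsf r_I(\sigma)\,z^{\kappa\cdot\sigma}g(\sigma)\,\tr_F(I,\sigma).
\end{equation}
\end{definition}

Rotating $z$ by $\pi$ replaces $\Phi^+=\Phi$ by the phase $\Phi^-(p)=-\Phi(-p)+\pi\ii\,\kappa\cdot p$.

\begin{proposition}\label{estimate}
For every phase there are two linear semiorthogonal decompositions $\{\CC_j^+\}$ and $\{\CC_j^-\}$ of $\D_\theta$, with the same index set but possibly different orders, and complex numbers $u_j=\Phi(0)+o(R)$, with the following properties.
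\begin{enumerate}
\item If $Q$ is large, then $\Sigma(F,g)\lesssim e^{\pm u_j/z}$ for each $F\in\CC_j^\pm$ and each amplitude $g$ for $\Phi^\pm$.
\item For each $j$, some elementary functor restricts to an equivalence $\CC_j^+\simeq\CC_j^-$.
\end{enumerate}
\end{proposition}

\subsection{The size of the terms}
Put $h(u)=\re(u\Log u-u)$. This function is continuous on $\C$, and integrating its gradient gives
\begin{equation}\label{modulus}
|h(u+v)-h(u)|\le C|v|\big(1+\big|\log(|u|+|v|)\big|\big).
\end{equation}
Stirling's formula and the reflection formula give
\begin{equation}\label{stirling}
z^\delta\Gamma(\delta)\lesssim e^{h(z\delta)/z},\qquad \frac{z^{-n}}{n!}\lesssim e^{h(-zn)/z},\qquad \frac{z^\delta}{\Gamma(1-\delta)}\lesssim e^{-h(-z\delta)/z},
\end{equation}
the first at a fixed distance from the poles of $\Gamma$.

At a pole $(I,\sigma)$, the point $z\sigma$ is within $O(z)$ of a real point $p$ with $w_i\cdot p\le0$ for $i\in I$. By \eqref{modulus}, such displacements do not affect $\lesssim$, and we ignore them. For real $p$ we have $\sum h(w_i\cdot p)=(\kappa\cdot p)\log|p|+O(|p|)$. So if $\Phi(0)=0$, the corresponding term of \eqref{sum} is
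\begin{equation}\label{term}
\lesssim\exp\frac{\big(\theta\log Q+\kappa\log(|p|/R)\big)\cdot p+C|p|}{z}.
\end{equation}
Write $|p|=RQ^{-s}$. As long as $\theta-s\kappa$ stays in a compact subset of the open cone of $I$, the term is therefore
\begin{equation}\label{plateau}
\lesssim\exp(-c|p|\log Q/z).
\end{equation}
In particular, terms with $|p|\ge cR$ do not matter in Proposition \ref{estimate}, and we may change the norm.

\subsection{Proof of Proposition \ref{estimate}}
We use induction on the rank of $K$ and then on the number of walls met by the ray $\theta-\R_{>0}\kappa$. We may assume $Z_\theta\ne\emptyset$ and $\Phi(0)=0$. Dividing $p$ and $z$ by a number $R_1$ replaces $R$ by $R/R_1$ and $\Phi$ by $\Phi(R_1p)/R_1+(\log R_1)\kappa\cdot p$, without changing the type or the sums. So we may prescribe $R$.

Suppose that the ray meets no wall; this includes rank zero. Then $-\kappa$ lies in the closed cone of each $I\in\B(\theta)$, so $\kappa\cdot p\ge0$ at the poles. By \eqref{term} every term is $\lesssim1$. The number of terms is polynomial in $1/z$, so the trivial decomposition with $u=0$ works.

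\smallskip\noindent\emph{Step 1: the first wall.}
Otherwise let $\theta_0=\theta-s_0\kappa$ be the first point of the ray on a wall $\lambda^\perp$. We choose the sign of $\lambda$ so that $r>0$, and use the notation of \S\ref{s:windows}. The point $\theta_0$ is generic in the wall, since $\theta_0\cdot d=\theta\cdot(d-(\kappa\cdot d/r)\lambda)$. Take $R=Q^{s_0}$, so that $d\Phi=\theta_0\log Q+b+o(1)$.

Write $\sigma=s\lambda+\sigma'$ and $p=z\sigma=x\lambda+p'$, with $\sigma',p'\in\Lambda'_\C$. We use a norm $|p|=\max(|x|,|p'|)$ such that $|w_i\cdot p'|\le|p'|/2$ for all $i$. Fix a small $\eta>0$ such that $\theta_-=\theta_0-\eta\kappa$ and $\theta'=\theta_0-2\eta\kappa'$ are generic for their weight systems. By \eqref{plateau}, the terms with $|p|>Q^\eta$ contribute $\lesssim\exp(-cQ^\eta/z)$. All $u_j$ below are bounded, so we discard these terms.

Decompose $\D_\theta$ by the intervals
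\[
\mathsf I_\pm=\{k\in\Z\mid |\im b\cdot\lambda+2\pi k|<\pi d_\pm\},
\]
and represent $F$ by an object of $\G(\mathsf I_+)$. Each pole $(J,\sigma')$ of the wall system defines a line $\C\lambda+\sigma'$. The trace $\tr_F(J,\sigma)$ at $x_J$ is defined on the whole line. It is a sum of exponentials $e^{2\pi\ii ks}$ with bounded coefficients, where $k$ runs over the $\lambda$-weights of $F$. At a pole $(J\cup\{i\},\sigma)$ it equals $\tr_F(J\cup\{i\},\sigma)$, because $x_J$ and $x_{J\cup\{i\}}$ are joined by a line of fixed points. Put
\[
\omega(s)=\mathsf r'_J(\sigma')\,z^{\kappa\cdot\sigma}g(\sigma)\,\tr_F(J,\sigma)\prod_{a_i\ne0}\Gamma(\delta_i(\sigma)),
\]
where $\mathsf r'$ refers to the wall system.

We call a pole of $\omega$ \emph{left} if it comes from some $a_i>0$, and \emph{right} otherwise. Left poles have $x\le|p'|/2$ and right poles have $x\ge-|p'|/2$. By \eqref{bases}, the terms for $\theta$ with $I\notin\B_0$ are the residues of $\omega$ at the left poles. Those for $\theta_-$ are the negatives of its residues at the right poles.

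In Steps 2 and 3, \eqref{stirling} bounds $\omega$ by $\exp((H(x)+\Delta)/z)$, where $H(x)$ is the exponent obtained on setting $p'=0$. By \eqref{modulus},
\[
\Delta\le(\theta_0\cdot p')\log Q+C|p'|\big(1+|\log|p'||+\log(1+|x|)\big).
\]
Moreover $\theta_0\cdot p'\le-c|p'|$, and these constants do not depend on $\eta$. So for small $\eta$ and $|p|\le2Q^\eta$ we have
\begin{equation}\label{Delta}
\Delta\le\begin{cases}-c|p'|\log Q&(|p'|\ge Q^{-2\eta}),\\ CQ^{-2\eta}\log Q&(|p'|\le Q^{-2\eta}),\end{cases}
\end{equation}
again with $c$ independent of $\eta$. The first bound therefore absorbs any further term of size $C|p'|(1+\eta\log Q)$. Vertical sides of the contours below are moved by $O(z)$ to keep them away from the poles.

\smallskip\noindent\emph{Step 2: the component $\G(\mathsf I_-)$.}
Let $F\in\G(\mathsf I_-)$ and write $x=\xi+\ii\upsilon$. For the part of $\omega$ of weight $k\in\mathsf I_-$ we have
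\begin{align*}
H(x)&=\re\Phi(x\lambda)-2\pi k\upsilon+\textstyle\sum_ih(a_ix)\\
&=rh(x)-\pi d_-|\upsilon|-(\im b\cdot\lambda+2\pi k)\upsilon+O(|\xi|)+o(|\upsilon|).
\end{align*}
Since $h(x)\le h(\xi)$, this gives
\begin{equation}\label{Hsmall}
H(x)\le r\xi\log|\xi|+C|\xi|-c|\upsilon|.
\end{equation}
Put $\xi_1=\max(|p'|,Q^{-\eta})$, and integrate $\omega$ around the rectangle $-Q^\eta\le\xi\le\xi_1$, $|\upsilon|\le Q^\eta$. It contains all the remaining left poles.

On its boundary we have $H+\Delta\le-cQ^{-\eta}\log Q$, by \eqref{Delta} and \eqref{Hsmall}. On the left side this is due to the term $r\xi\log|\xi|$, and on the horizontal sides to $-c|\upsilon|$. On the right side it is due to $r\xi\log|\xi|$ if $\xi_1=Q^{-\eta}$, and to $\Delta$ if $\xi_1=|p'|$. The same bound holds at the enclosed right poles when $|p'|>Q^{-\eta}$. By \eqref{plateau} it also holds for the terms with $I\in\B_0$ and $Q^{-\eta}\le|p|\le Q^\eta$.

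By the residue theorem, $\Sigma(F,g)$ thus differs from the sum for $\theta_-$ with radius $Q^{-\eta}$ by $\lesssim\exp(-cQ^{-\eta}\log Q/z)$. On this smaller ball $\Phi$ is a phase of type $(\theta_-,b)$, and one wall fewer lies ahead. The induction hypothesis decomposes $\D_{\theta_-}$, with numbers $u_j=o(Q^{-\eta})$. The error is $\lesssim e^{u_j/z}$ for each of them.

\smallskip\noindent\emph{Step 3: the components $\iota_k\D'$.}
These occur for the $r$ integers $k$ with $|\im b\cdot\lambda+2\pi k+\pi d_-|<\pi r$. Let $F=\iota_k(G)$. Its support contains no $x_I$ with $I\in\B_0$. The Koszul resolution gives
\[
\tr_F(J,\sigma)=\tr_G(J,\sigma')\,e^{2\pi\ii ks}\prod_{a_i<0}(1-e^{-2\pi\ii\delta_i}).
\]
Since $\Gamma(\delta)(1-e^{-2\pi\ii\delta})=2\pi\ii e^{-\pi\ii\delta}/\Gamma(1-\delta)$, there are no right poles, and
\begin{align*}
H(x)&=\re\Phi(x\lambda)-(2\pi k+\pi d_-)\upsilon+\sum_{a_i>0}h(a_ix)-\sum_{a_i<0}h(-a_ix)\\
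&=\re\Psi_*(x)+o(|x|),\qquad \Psi_*(x)=rx(\Log x-\Log x_*-1).
\end{align*}
Here $r\Log x_*=-b\cdot\lambda-\ii(2\pi k+\pi d_-)-\sum a_i\log|a_i|$. As $k$ varies, $x_*$ runs through all roots of
\begin{equation}\label{roots}
x_*^r=e^{-b\cdot\lambda}\prod_{a_i\ne0}a_i^{-a_i}.
\end{equation}
By the condition on $b$, no root is real or purely imaginary.

Put $\xi_1=|\re x_*|$. If $|p'|>\xi_1$, then $H\le C+C|p'|(1+\eta\log Q)$ at the left poles. By \eqref{Delta} these terms are $\lesssim\exp(-c\log Q/z)$, and we discard them.

If $|p'|\le\xi_1$, we write the sum of residues as the integral around the rectangle $-Q^\eta\le\xi\le\xi_1$, $|\upsilon|\le2|x_*|$. When $\re x_*<0$ we move one horizontal side, without crossing the real axis, so that it passes through $x_*$. In both cases $x_*$ lies on the contour. We have
\[
\partial_\xi\re\Psi_*=r\log|x/x_*|,\qquad\partial_\upsilon\re\Psi_*=r(\Arg x_*-\Arg x).
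\]
Hence $\re\Psi_*$ decreases strictly as we follow the contour from $x_*$ to the left side in either direction. For large $|x|$ on the contour it is at most $-c|x|\log|x|$.

Fix a short segment $\mathsf s$ of the contour centred at $x_*$. The rest of the contour contributes $\lesssim\exp((\re\Psi_*(x_*)-c)/z)$. The second derivative of $\re\Psi_*$ along $\mathsf s$ is negative, because $\Psi_*''(x_*)=r/x_*$.

For $x$ near $x_*$ and complex $p'$ with $|p'|\le R':=Q^{-2\eta}$, put $v_i=w_i\cdot p$ and
\begin{equation}\label{Psi}
\Psi(p)=\Phi(p)+2\pi\ii kx+\sum_{a_i\neq0}(v_i\log v_i-v_i).
\end{equation}
Here $\log v_i=\Log v_i$ if $a_i>0$, and $\log v_i=\Log(-v_i)-\pi\ii$ if $a_i<0$. Then $\re\Psi(x\lambda)=H(x)$, and $\Psi(p)\to\Psi_*(x)$ uniformly as $Q\to\infty$. So $\Psi$, as a function of $x$, has a unique critical point $x(p')=x_*+o(1)$. Let $\Phi'(p')$ be the critical value. It is holomorphic in $p'$, and
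\[
d\Phi'=\theta_0\log Q+b'+o(1),\qquad b'=\Big(b+\sum_{a_i\ne0}w_i\log(a_ix_*)\Big)\Big|_{\Lambda'}.
\]
For $0\ne d\in\Lambda'$, the number $\im b'\cdot d$ is congruent modulo $\pi\Q$ to $\im b\cdot(d-a\lambda)$ for some $a\in\Q$. Hence $\Phi'$, with radius $R'$, is a phase of type $(\theta',b')$.

Define $g'(\sigma')$ as the integral over $x\in\mathsf s$ of
\[
\frac1{2\pi\ii}\,z^{(\kappa-\kappa')\cdot\sigma}g(\sigma)\,e^{2\pi\ii ks}\prod_{a_i<0}(1-e^{-2\pi\ii\delta_i})\prod_{a_i\ne0}\Gamma(\delta_i)\,ds .
\]
The integrand is $\lesssim e^{\Psi/z}$. Replace $\mathsf s$ by its translate centred at $x(p')$, together with two short connecting segments. By concavity, $\re\Psi\le\re\Phi'(p')$ on the new path. Thus $g'$ is an amplitude for $\Phi'$.

The integrals over $\mathsf s$ on the lines with $|p'|\le R'$ add up to the sum $\Sigma(G,g')$ of the wall system. On the lines with $R'<|p'|\le\xi_1$ we use the path centred at $x(0)$. There $H\le\re\Phi'(0)$, so by \eqref{Delta} these lines contribute $\lesssim\exp((\re\Phi'(0)-cR'\log Q)/z)$. The induction hypothesis decomposes $\D'$, with numbers $u_j=\Phi'(0)+o(R')=\Psi_*(x_*)+o(1)$. All errors in this step are $\lesssim e^{u_j/z}$ for each of them.

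\smallskip\noindent\emph{Step 4: the opposite phase.}
Steps 2 and 3 refine the decomposition of Step 1 to $\{\CC_j^+\}$ and prove (1) for $\Phi^+$. Now apply them to $\Phi^-$, which has type $(\theta,b+\pi\ii\kappa)$. Step 2 leads to the restriction of $\Phi^-$, to which the induction hypothesis already applies.

In Step 3 the roots \eqref{roots} change sign. By \eqref{Psi}, the function attached to $\Phi^-$ and $-x_*$ is $-\Psi(-p)+\pi\ii\kappa'\cdot p+2\pi\ii\nu\cdot p$ for some $\nu\in\Lambda^\vee$. Since it has a critical point tending to $-x_*$, we have $\nu\cdot\lambda=0$. The new wall phase is therefore $(\Phi')^-+2\pi\ii\nu$. The term $2\pi\ii\nu$ is removed by twisting $G$ with a character.

So we may use the decompositions with sign $-$ given by the induction hypothesis, twisted in this way. They define $\{\CC_j^-\}$ and give (1) with the numbers $-u_j$. Property (2) follows from the induction hypothesis and Lemma \ref{elementary}. \qed

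\section{Correspondences}
\subsection{The toric stack attached to $X$}\label{s:setting}
We return to the setting of \S\ref{s:main}. After adding a variable and the equation which sets it to zero, we may assume $\ell\ge1$. Let $E$ be the representation with weights $L_j$, so that $f\colon V\to E$ is equivariant. We also write $E$ for the associated bundles, and put $\epsilon=\sum L_j$. Consider the weight system
\[
U=V\oplus E^\vee=\C^N,\qquad (w_i)=(D_1,\dots,D_n,-L_1,\dots,-L_\ell),
\]
and the invariant function $W(x,v)=\langle v,f(x)\rangle$. The sum of the weights is $\kappa$.

Choose a generic $\theta$ so close to $\kappa$ that $\theta+\R_{\ge0}\kappa$ meets no wall. By (b), all points of $\hX^{ss}$ are stable, so $\hX^{ss}=\hX\cap V_\theta$. Thus $X$ is the transverse zero locus of $f$ in $Y=[V_\theta/K]$.

The stack $Z=Z_\theta$ contains the total space $Z^\circ$ of $E^\vee$ over $Y$ as an open substack. The critical locus of $W$ in $Z^\circ$ is $X$, embedded in the zero section. As $X$ is compact, the critical locus in $Z$ is a disjoint union $X\sqcup X'$ of closed subsets.

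Let $A=\operatorname{Spec}\C[U]^K$. The subgroup $\C^*\subset\T$ which scales $E^\vee$ contracts $A$ to a point $0$. The inertia stack $IZ$ is the disjoint union of the toric stacks $Z^g=[U_\theta^g/K]$, $g\in K$. The natural map $\pi\colon IZ\to A$ is proper.

\subsection{The convolution algebra}
Let $\bA$ be the $\T$-equivariant cohomology of $IZ\times IZ$ with supports in $IZ\times_AIZ$, and let $\bA_0$ be its non-equivariant version. These are algebras under convolution \cite[\S2.7]{CG}. We write $\gamma^t$ for the transpose of $\gamma$. The algebra $\bA$ is a finite module over $H_\T^\bullet(\mathrm{pt})=\C[m]$, and it acts on the free module $H_\T^\bullet(IZ)$. The algebra $\bA_0$ acts on the cohomology of $IZ$ with supports over any closed subset of $A$.

\begin{lemma}\label{faithful}
The action of $\bA$ on $H^\bullet_\T(IZ)$ is faithful.
\end{lemma}
\begin{proof}
Let $\gamma$ act by zero. The equivariant cohomology of a simplicial toric variety is generated over $\C[m]$ by invariant divisors. So restriction to the preimage of an invariant open subset of $A$ is surjective, and the restriction of $\gamma$ also acts by zero.

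Suppose $\gamma\ne0$. Build up $A$ through open subsets by adding one orbit at a time, and let $O$ be the first orbit at which the restriction of $\gamma$ becomes non-zero. This restriction is the push-forward of a non-zero Borel--Moore class $\gamma_O$ over $O$. Choose $a\in O$ and put $P=\pi^{-1}(a)$. The stabilizer $\T_a$ is connected, because the monoid of $K$-invariant monomials is saturated in $\Z^N$.

Over the smallest invariant open neighbourhood of $O$, the coarse space of $IZ$ is $\T\times_{\T_a}Z'$. Here $Z'$ has finitely many $\T_a$-fixed points, and they all lie in $P$. The class $\gamma_O\in H^{\T_a}_\bullet(P\times P)$ acts by zero on $H^\bullet_{\T_a}(Z')$. After localization, the former group is the matrix algebra on the set of fixed points and the latter is its standard module. Hence $\gamma_O$ is a torsion element.

Take a generic cocharacter of $\T_a$ which contracts the transverse slice in $A$ to $a$. Then $P$ is the union of the repelling cells of the fixed points of $Z'$. Each cell is a finite quotient of an affine space. So $H_\bullet^{\T_a}(P\times P)$ is a free module, a contradiction.
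\end{proof}

\begin{corollary}\label{AR}
Put $H_k=H^\bullet_\T(IZ)/(m)^k$. For large $k$, the map $\bA\to\bA_0$ factors through the image of $\bA$ in $\End(H_k)$.
\end{corollary}
\begin{proof}
By Lemma \ref{faithful} and the Artin--Rees lemma, the kernel of $\bA\to\End(H_k)$ lies in $(m)\bA$ for large $k$.
\end{proof}

We fix such a $k$. The same statement then holds for the completion $\widehat\bA$ by degree.

\subsection{Operators on the cohomology of $X$}
The algebra $\bA_0$ acts on
\[
\bH=H^\bullet(IZ,\{\re W>0\}).
\]
Choose Hermitian metrics on the line bundles $L_j$, and let $\bar f\colon Y\to Z^\circ$ be the section dual to $f$, so that $W\circ\bar f=|f|^2$. Let $\mathcal U$ be a small open tubular neighbourhood of $X$ in $Y$. Multiplying $\bar f$ by a positive function, we get a section $\vartheta\colon\mathcal U\to Z$ such that $W\circ\vartheta\to\infty$ at the boundary. Then $\vartheta$ and $-\vartheta$ are proper embeddings, and they meet transversally along $X$.

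Pull-back by $\vartheta$ and the Thom isomorphism define $\out\colon\bH\to H^\bullet(X)$. Push-forward by $-\vartheta$ defines $\inn\colon H^\bullet(X)=H^\bullet(\mathcal U)\to\bH$. We normalize its sign so that $\out\circ\inn=\id$, and put
\[
\op(\gamma)=\out\circ\gamma\circ\inn\in\End(H^\bullet(X)).
\]
This is a topological form of localization by a cosection \cite{KL}.

\begin{lemma}\label{op}
\begin{enumerate}
\item There is a decomposition $\bH=\bH_X\oplus\bH'$ into the contributions of $X$ and of the other critical points of $W$ on $IZ$. The map $\out$ kills $\bH'$, and $\inn$ is an isomorphism onto $\bH_X$.
\item We have $\op(\gamma^t)=\op(\gamma)^*$ for $\gamma$ of even degree. The operator $\op(\gamma)$ is locally constant when $f$ varies among transverse sections.
\end{enumerate}
\end{lemma}
\begin{proof}
The complex $R\Gamma_{\{\re W\le0\}}R\pi_*\C$ on $A$ is constant along the orbits of the contracting group $\R_{>0}$. So its cohomology $\bH$ is its stalk at $0$. By properness, this is the cohomology of $\pi^{-1}(0)$ with coefficients in the vanishing cycle complex $(R\Gamma_{\{\re W\le0\}}\C)|_{W=0}$. That complex is supported on the critical locus, which gives the decomposition.

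The pair $(Z^\circ,\{\re W>0\})$ retracts fibrewise onto $(Y,Y\setminus X)$. Hence $\out$, which depends only on the germ along $X$, is an isomorphism on $\bH_X$. The image of $-\vartheta$ meets $\{W=0\}$ only in $X$, so $\inn$ takes values in $\bH_X$. This proves (1).

Up to a fixed sign, the kernel of $\op(\gamma)$ is the pull-back of $\gamma$ by $(-\vartheta)\times\vartheta$, a class supported on $X\times X$. The homotopy $(-e^{\ii\psi}\vartheta)\times(e^{\ii\psi}\vartheta)$, $0\le\psi\le\pi$, preserves this support condition and exchanges the two signs. Varying $f$ preserves it as well. This proves (2).
\end{proof}

\section{Semiorthogonal decompositions of $D^b(X)$}
\subsection{Singularity categories}
All categories are taken with their dg enhancements. Let $Z_W=\{W=0\}\subset Z$. For a smooth projective variety $S$, which will be a point or $X$, put
\[
\Sg(S)=D^b([S\times Z_W/\C^*])\big/\Perf([S\times Z_W/\C^*]).
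\]
We use Kn\"orrer periodicity \cite{Is,Sh} in the equivariant form of \cite{Hi}. For a regular section of a vector bundle, it identifies the derived category of the zero locus with the graded singularity category of $\{W=0\}$ in the dual bundle. The equivalence is pull-back along the bundle followed by push-forward. Thus the analogue of $\Sg(S)$ for $Z^\circ$ is $D^b(S\times X)$. By (a), its analogue for $[U/K]$ is $D^b([S\times\hX/K])$.

The category $\Sg(S)$ is built from $\D_\theta$ in three steps. Tensoring over $\Perf(B\T)$ with $\Perf(S\times B\C^*)$ gives $D^b([S\times Z/\C^*])$, by \cite{BFN}. Taking modules over the Koszul algebra of $W$ gives $D^b([S\times Z_W/\C^*])$. Finally we divide by the thick subcategory generated by the free modules.

Each step is functorial for functors which are linear over $\Perf([A/\T])$. As $A$ is affine, that category is generated by the characters of $\T$. So a linear decomposition of $\D_\theta$ induces a semiorthogonal decomposition of $\Sg(S)$, and elementary functors act on $\Sg(S)$.

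\begin{lemma}\label{split}
There is an orthogonal decomposition $\Sg(S)=\Sg_X(S)\times\Sg'(S)$, where $\Sg_X(S)$ consists of the objects which are perfect away from $S\times X$. Restriction to $Z^\circ$ gives $\Sg_X(S)\simeq D^b(S\times X)$.
\end{lemma}
\begin{proof}
By the main theorem of \cite{HL}, a window subcategory of $D^b([U/(K\times\T)])$ restricts isomorphically to $\D_\theta$. It is stable under the characters of $\T$. Hence $\Sg(S)$ is a retract of $D^b([S\times\hX/K])$, and so it is idempotent complete.

Morphisms in $\Sg(S)$ are the hypercohomology of the complexes of local homomorphisms between matrix factorizations (see \cite{PV,Sh}). These complexes are acyclic off the critical locus $S\times(X\sqcup X')$. So every morphism space splits into two parts, compatibly with composition, and the resulting idempotents split the objects. Restriction to $Z^\circ$ is fully faithful on the first factor and kills the second. It is essentially surjective because coherent complexes extend.
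\end{proof}

For $G\in D^b([S\times Z_W/\C^*])$, take the orbifold Chern character of its push-forward to $S\times Z$, with supports in $\{W=0\}$. Let $\cl(G)$ be its image in $H^\bullet(S)\otimes\bH$.

\begin{lemma}\label{class}
The class $\cl(G)$ depends only on the image of $G$ in $\Sg(S)$. If $G\in\Sg_X(S)$ corresponds to $F\in D^b(S\times X)$, then
\[
\cl(G)=(2\pi\ii)^\ell\,(\id\otimes\inn)\big(\Td(E)^{-1}\Ch(F)\big).
\]
\end{lemma}
\begin{proof}
Where $G$ is perfect, its class is $\Ch(G)$ times the pull-back by $W$ of a class in $H^2(\C,\C\setminus0)$. The latter dies in $H^2(\C,\{\re>0\})=0$. By Lemma \ref{op}(1), $\cl$ therefore kills perfect complexes, and it maps $\Sg_X(S)$ into $H^\bullet(S)\otimes\bH_X$. It remains to compute $\out(\cl(G))$, which can be done on $Z^\circ$. There $G$ is the pull-back of the push-forward of $F$ to $S\times Y$, and the Riemann--Roch theorem for $X\subset Y$ gives the formula.
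\end{proof}

\subsection{Hochschild homology of the components}
\begin{proposition}\label{Bside}
A linear decomposition $\{\CC_j\}$ of $\D_\theta$, with projections $\pr_j$, induces a semiorthogonal decomposition $\{\A_j\}$ of $D^b(X)$ and elements $e_j\in\widehat\bA$ with the following properties.
\begin{enumerate}
\item For $F\in\D_\theta$ we have $e_j\Ch(F)=\Ch(\pr_jF)$, where $\Ch$ is the equivariant orbifold Chern character.
\item If $\hat\Gamma_X\Td(E)\alpha\in\Gamma(\HH(\A_j))$, then $e_j\,\inn(\alpha)=\inn(\alpha)$.
\item If components of two linear decompositions are equivalent by an elementary functor, then the induced subcategories of $D^b(X)$ have isomorphic Hochschild homology.
\end{enumerate}
\end{proposition}
\begin{proof}
Components of a semiorthogonal decomposition are closed under direct summands. So the projections preserve both factors in Lemma \ref{split}, and we obtain $\{\A_j\}$. Twists by characters preserve both factors too. Thus an equivalence as in (3) induces a Fourier--Mukai equivalence between the subcategories of $D^b(X)$, and (3) follows from \cite[\S4.2]{SS}.

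The kernel of $\pr_j$ is the perfect complex $(\id\otimes\pr_j)(\mathcal O_\Delta)$ on $[Z\times Z/\T]$; compare \cite{Ku}. It is supported on $Z\times_AZ$, since $\pr_j$ is linear over $A$. Let $e_j$ be its Chern character with supports, multiplied by the orbifold Todd class of the source factor and by $(2\pi\ii)^{-\dim Z}$. The Riemann--Roch theorem for proper morphisms of Deligne--Mumford stacks \cite{To} gives $e_j\cl(G)=\cl(\pr_jG)$. Applied to finite-dimensional approximations of the Borel construction, it gives (1).

Take $S=X$, and let $\mathcal P_j\in D^b(X\times X)$ be the kernel of the projection onto $\A_j$. It lies in the thick subcategory generated by $D^b(X)\boxtimes\A_j$ \cite{Ku}. So the corresponding object of $\Sg_X(X)$ lies in the $j$-th component, and its class is fixed by $e_j$. The second K\"unneth components of $\Ch(\mathcal P_j)$ span $\HH(\A_j)/\sqrt{\Td_X}$. Hence Lemma \ref{class} gives (2).
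\end{proof}

\section{The quantum connection of $X$}
\subsection{A hypergeometric correspondence}
From now on $p$ denotes the tautological class, so that $H^\bullet_{K\times\T}(U)=\C[p,m]$ and $\delta_i(p)$ is the class of the $i$-th coordinate hyperplane. Let $\bR$ be the cycle on $Z\times_A[U/K]$ obtained by taking the closure of the diagonal cycle of $Z$. As a correspondence, it extends classes from $Z$ to $[U/K]$ and preserves supports over $A$.

For $d\in\Lambda_\Q$, let $U^d_{\ge0}\supset U^d_0$ be the subspaces spanned by the coordinates with $w_i\cdot d\in\Z_{\ge0}$ and with $w_i\cdot d=0$, respectively. We regard $Z_d=[(U^d_{\ge0}\cap U_\theta)/K]$ as a closed substack of $Z^g\subset IZ$, where $g=e^{-2\pi\ii d}$. Define an operator $T_d(z)$ from the cohomology of $[U/K]$ to that of $IZ$ as follows.
\begin{itemize}
\item Restrict to $[U_0^d/K]$.
\item Apply the automorphism extending $p\mapsto p+zd$. It exists because a multiple of the cocharacter $d$ acts trivially on $U_0^d$.
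\item Pull back to $Z_d$ by the projection $U^d_{\ge0}\to U_0^d$, and push forward to $IZ$.
\end{itemize}
This projection commutes with the maps to $A$. So $T_d(z)$ preserves supports over $A$, also in the presence of a second factor, and $T_d(z)\bR$ is an element of $\bA[z]$.

For a class $u$ of degree two, put
\[
\langle u\rangle_a=\prod_{l=1}^a(u+lz)^{-1}\quad(a\ge0),\qquad\langle u\rangle_a=\prod_{l=a+1}^{-1}(u+lz)\quad(a<0).
\]
Define an $\End(H^\bullet(X))$-valued series by
\begin{equation}\label{Ifunction}
I(q,z)=\sum_{d\in\Lambda}q^dI_d(z),\qquad I_d(z)=(-1)^{\epsilon\cdot d}\prod_{i=1}^N\langle w_i\cdot p\rangle_{w_i\cdot d}\ \op(T_d(z)\bR).
\end{equation}
Curve classes on $X$ are recorded by their images in $\Lambda$.

\begin{proposition}\label{Aside}
There is a scalar Laurent polynomial $\tau(q)$ such that
\[
L(q,z)I(q,z)=e^{\tau(q)/z}P(q,z),
\]
where $P$ and $P^{-1}$ are Laurent polynomials in $q$ and polynomials in $z$.
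\end{proposition}

\subsection{Proof of Proposition \ref{Aside}}
\emph{Step 1: classes on $\hX$.}
Let $\alpha\in H^\bullet(X)$. Pull-back gives an isomorphism $H^\bullet_K(V,V\setminus\hX)\simeq H_K^\bullet(U,\{\re W>0\})$. Let $\beta$ be the class corresponding to $\bR\,\inn(\alpha)$. It is an equivariant Borel--Moore class on $\hX$ whose restriction to $X$ is $\alpha$.

For $d\in\Lambda$, we use subscripts such as $\ge0$ for the weight subspaces of $V$ and $E$ with respect to $d$. Put $Y_d=[(V_{\ge0}\cap V_\theta)/K]$ and $F_d=X\cap Y_d$. Let $\beta_d$ be the class on $Y_d$ obtained by restricting $\beta$ to $V_0$, shifting by $zd$ and pulling back. The substack $Z_d\subset Z$ is cut out by the coordinates of $V_{<0}\oplus(E_{>0})^\vee$. The section $\bar f$ pulls the Thom class of $(E_{>0})^\vee$ back to $(-1)^{\dim E_{>0}}e(E_{>0},f)$, where $e(\cdot,\cdot)$ denotes the localized Euler class. All signs in \eqref{Ifunction} then cancel, and
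\begin{equation}\label{explicit}
I_d(z)\alpha=\prod_{i=1}^n\langle D_i\rangle_{D_i\cdot d}\,
\frac{\prod_j\prod_{0<l<L_j\cdot d}(L_j+lz)}{\prod_j\prod_{L_j\cdot d\le l<0}(L_j+lz)}\ \beta_d\,e(E_{>0},f)\cap[Y_d].
\end{equation}
The right side is a homology class on $F_d$, pushed forward to $X$.

We claim that $\beta$ is a sum of classes $\nu_*\beta'$, where $\nu\colon M\to\hX$ is an equivariant projective morphism from a smooth variety and $\beta'\in H_K^\bullet(M)$. Lemma \ref{class}, with $S=X$ and $F=\mathcal O_\Delta$, shows that $\inn$ is induced by an algebraic cycle on $X\times Z_W$. Hence $\bR\circ\inn$ is induced by an equivariant Chow class on $X\times\{W=0\}\subset X\times U$.

The hypersurface $\{W=0\}$ equals $\hX\times E^\vee$ over $\hX$, and is a vector bundle over $V\setminus\hX$. By the localization sequence, our Chow class is the pull-back of a class on $X\times\hX$, plus the intersection of a class on $X\times U$ with the divisor $\{W=0\}$. The second summand dies in cohomology relative to $\{\re W>0\}$. So $\alpha\mapsto\beta$ is induced by an equivariant Chow class on $X\times\hX$. Such classes are generated over $\C[p]$ by invariant subvarieties \cite{Br}, and resolving these proves the claim.

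By linearity, we treat one summand $\beta=\nu_*\beta'$ in Steps 2 and 3. We write $I_{\beta,d}$ for the right side of \eqref{explicit}.

\smallskip\noindent\emph{Step 2: the series as a residue.}
We use $(0+)$-stable quasimaps to $[\hX/K]$ \cite{CKM}. Let $\mathcal Q_d$ be the graph space of degree $d$ quasimaps from a parametrized $\mathbb P^1$. Evaluation at $0\in\mathbb P^1$ gives a morphism $\ev_0\colon\mathcal Q_d\to[\hX/K]$. Its relative obstruction theory at a quasimap $u$ is dual to
\[
R\Gamma\big(u^*[\operatorname{Lie}K\to V\to E]\otimes\mathcal O(-[0])\big),
\]
with $V$ in degree zero. The first arrow of the pulled-back complex is injective. The second has torsion cokernel, since $u$ maps generically to $X$. So the cohomology lies in degrees $0$ and $1$, and the obstruction theory is perfect.

As $[M/K]$ is smooth, the projective scheme $\widetilde{\mathcal Q}_d=\mathcal Q_d\times_{[\hX/K]}[M/K]$ acquires a virtual class. It is equivariant for the rotation of $\mathbb P^1$, whose equivariant parameter we call $z$. The fixed quasimaps with all their degree at $0$ form a copy of $F_d$. We claim that the contribution of the fixed loci over $F_d$ to the virtual localization formula \cite{GP} for $\beta'\cap[\widetilde{\mathcal Q}_d]^{\rm vir}$ pushes forward to $I_{\beta,d}$.

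Put $\mathcal V=\bigoplus\mathcal O_{\mathbb P^1}(D_i\cdot d)$ and $\mathcal E=\bigoplus\mathcal O_{\mathbb P^1}(L_j\cdot d)$, and let $\mathsf t$ be the coordinate on $\mathbb P^1$. A pair $(y,x')\in M\times H^0(\mathcal V(-1))$ defines a section $x(\mathsf t)=\nu(y)_{\ge0}+\mathsf t\,x'(\mathsf t)$ of $\mathcal V$. In the quotient by $K$ of an open set of such pairs, $\widetilde{\mathcal Q}_d$ is the zero locus of the section
\begin{equation}\label{naive}
\Big(\nu(y)_{<0},\ 0,\ \frac{f(x(\mathsf t))-f(x(0))}{\mathsf t}\Big)\quad\text{of}\quad V_{<0}\oplus H^1(\mathcal V)\oplus H^0(\mathcal E(-1)).
\end{equation}
This gives a second obstruction theory. In $K$-theory $V_{<0}+H^1(\mathcal V)=H^1(\mathcal V(-1))$. So the first virtual tangent bundle equals the second plus $H^1(\mathcal E(-1))$.

Over $F_d$, the Chern roots of $H^1(\mathcal E(-1))$ are $L_j+lz$ with $L_j\cdot d\le l<0$, and none of them is fixed. By Siebert's formula \cite{Si}, the virtual class of a projective scheme depends only on the $K$-class of its obstruction theory. Hence the two theories induce the same virtual class on the fixed loci over $F_d$. The residue for the first theory is thus the residue for the second divided by $e(H^1(\mathcal E(-1)))$, which is the denominator in \eqref{explicit}.

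For the second theory, the push-forward of $\beta'\cap[\widetilde{\mathcal Q}_d]^{\rm vir}$ to $\mathcal Q_d$ is a class with supports on the smooth stack of quasimaps to $Y$. It is the product of $\ev_0^*\beta$, of $e(H^1(\mathcal V))$, and of the localized Euler class of the last component of \eqref{naive}. Its residue is found by restricting to the fixed component $Y_d$ and dividing by the Euler class of the normal bundle.

The class $\ev_0^*\beta$ restricts to $\beta_d$. The bundle $H^1(\mathcal V)$ and the normal bundle together give $\prod_i\langle D_i\rangle_{D_i\cdot d}$. The Chern roots of $H^0(\mathcal E(-1))$ are $L_j+lz$ with $0\le l<L_j\cdot d$. They give $e(E_{>0},f)$ and the numerator in \eqref{explicit}. This proves the claim.

\smallskip\noindent\emph{Step 3: polynomiality.}
Now take the graph space with one marked point, constrained to lie over $\infty$. Stability excludes rational tails, so each domain is $\mathbb P^1$ with at most a chain attached at $\infty$. Evaluation at $0$ is still defined. The same argument gives a virtual class on the fibre product with $[M/K]$, which is proper. The equivariant push-forward to $X$ of $\beta'$ capped with this class, by evaluation at the marked point, is a polynomial in $z$.

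We compute it by localization, as in \cite[\S5]{CK1}. The fixed loci are fibre products over $X$ of the loci of Step 2 with spaces of two-pointed quasimaps to $X$. The node is not a base point, so the obstruction theory splits there in the usual way. Smoothing the node contributes $(-z-\psi_1)^{-1}$. Summing over degrees, we find that
\begin{equation}\label{poly}
L^{0+}(q,z)\sum_dq^dI_{\beta,d}(z)\quad\text{has no negative powers of }z.
\end{equation}
Here $L^{0+}$ is defined like $L$, with quasimaps in place of stable maps.

\smallskip\noindent\emph{Step 4: wall-crossing.}
The points of $\hX^{ss}$ are $\kappa$-stable. Hence every non-zero quasimap degree has $\kappa\cdot d>0$, and only finitely many have a given value of $\kappa\cdot d$. Put $\deg q^d=\kappa\cdot d$ and $\deg z=1$, and use half the cohomological degree. The usual small $I$-function $I^{\rm sm}$ is homogeneous of degree zero. So the part of $zI^{\rm sm}-z$ with non-negative powers of $z$ is a scalar $\tau(q)$ of degree one.

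Zhou's theorem \cite[\S1.11]{Zh} applies to projective GIT quotients of affine local complete intersection varieties whose semistable locus is smooth and stable. In genus zero it states that quasimap descendant invariants with at least two arbitrary insertions equal the Gromov--Witten invariants with this part of $zI^{\rm sm}-z$ inserted in the background. By the string equation, $L^{0+}=e^{-\tau/z}L$.

By \eqref{poly}, $P=e^{-\tau/z}LI$ has no negative powers of $z$. It is homogeneous of degree zero, and its term with $d=0$ is the identity. All its other terms therefore lower the cohomological degree, and there are finitely many of them. So $P$ is unipotent. \qed

\begin{remark}
Let $X$ be a complete intersection of index one and degrees $L_j$ in a projective space, of dimension at least three. A primitive class has a lift $\beta$ with $\beta_d=0$ for all $d>0$. Then \eqref{poly} shows that $c_1(X)*_0$ acts on it by $-\tau(1)=-\prod_jL_j!$. This is the eigenvalue found in \cite{Ke}.
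\end{remark}

\section{Proof of the main theorem}
Let $\mathfrak t$ be the image of $\Lambda^\vee_\C$ in $H^2(X)$. Replacing $t$ by $t+a\kappa$ multiplies the exponents by $e^a$. So the points $t\in\mathfrak t^\circ$ for which $(t,0)$ is separated are dense. Fix $b$ as in the definition of a phase, and choose a sequence of lifts $t\in\Lambda_\C^\vee$ of such points with
\[
\Phi:=-t+\pi\ii\epsilon=\theta\log Q+b+o(1).
\]
The linear function $\Phi$ is a phase with $R=1$, and $\Phi^-=\Phi+\pi\ii\kappa$. Let $\CC_j^\pm$ and $u_j=o(1)$ be given by Proposition \ref{estimate}. Let $\A_j^\pm$ and $e_j^\pm$ be given by Proposition \ref{Bside}. We fix a large $Q$. In what follows, the sign $+$ goes with the ray $\arg z=0$ and the sign $-$ with the ray $\arg z=\pi$. The symbol $\lesssim$ refers to $|z|\to0$.

For $d\in\Lambda_\Q$ put $\Gamma_{i,d}=\Gamma(\delta_i(p-d))$ if $w_i\cdot d\notin\Z_{\ge0}$, and $\Gamma_{i,d}=\delta_i(p)\Gamma(\delta_i(p-d))$ otherwise. These are power series in $\delta_i(p)$. Define
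\[
\bZ_d=e^{\Phi(p-d)}z^{\kappa\cdot(p-d)}\prod_{i=1}^N\Gamma_{i,d}\cdot T_d(-1)\bR\in\widehat\bA,\qquad\bZ=\sum_{d\in\Lambda_\Q}\bZ_d .
\]

\begin{lemma}\label{transfer}
The series $\bZ^t$ converges in $\bA_0$, and $\|\bZ^te_j^\pm\|\lesssim e^{u_j/z}$ on the corresponding ray.
\end{lemma}
\begin{proof}
By Corollary \ref{AR}, it suffices to prove this in $\End(H_k)$. The Chern characters of characters of $K\times\T$ span $H_k$, since they separate the components of $IZ$ and generate the truncated cohomology ring of each. By Proposition \ref{Bside}(1), it therefore suffices to bound $\bZ^t\Ch(F)$ for $F\in\CC_j^\pm$.

By Poincar\'e duality, the coordinates of $\bZ_d^t\Ch(F)$ are Taylor coefficients at $m=0$ of the integrals
\begin{equation}\label{integral}
\int_{IZ}\bZ_d(\xi)\,\Ch(F),
\end{equation}
where $\xi$ runs over a basis of the compactly supported equivariant cohomology of $Z$. The class $\bR\xi$ is a polynomial $g_\xi(p,m)$.

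We evaluate \eqref{integral} by localization on $Z_d$. Its fixed points are the $I\in\B(\theta)$ with $w_i\cdot d\in\Z_{\ge0}$ for $i\in I$. Let $p_I$ solve $\delta_i(p_I)=0$ for $i\in I$. Then $(I,\sigma)$ with $\sigma=p_I-d$ is a pole, and every pole arises once in this way. The tangent weights cancel the extra factors $\delta_i(p)$ with $i\notin I$, and $u\Gamma(u-n)$ equals $(-1)^n/n!$ at $u=0$. So the contribution of $I$ is
\[
\mathsf r_I(\sigma)\,z^{\kappa\cdot\sigma}e^{\Phi(\sigma)}g_\xi(\sigma,m)\,\tr_F(I,\sigma).
\]
This is a term of \eqref{sum}, with $|z|$ in place of $z$ and with an amplitude for $\Phi^\pm$.

By Proposition \ref{estimate}, the terms with $|z\sigma|\le1$ have sum $\lesssim e^{u_j/z}$. By the choice of $\theta$, the character $\kappa$ lies in the closed cone of each $I\in\B(\theta)$. So \eqref{term}, which holds for all $p$ as $\Phi$ is linear, bounds each remaining term by $\exp(-c|\sigma|\log Q)$. These terms have a convergent sum which is $\lesssim\exp(-c\log Q/|z|)$. All estimates are uniform on $\mathsf M$.

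On the polydisc $|m_i|\le\varepsilon^i$, with $\varepsilon$ small, the function \eqref{integral} can have poles only along hyperplanes through the origin. Since it is a power series in $m$, it is holomorphic there. Cauchy's formula on $\mathsf M$ now gives the convergence and the bound for each Taylor coefficient.
\end{proof}

\begin{lemma}\label{growth}
If $\alpha\in\Gamma(\HH(\A_j^\pm))$, then $\|y_\alpha(t,z)\|\lesssim e^{(u_j+\tau(q))/z}$ on the corresponding ray.
\end{lemma}
\begin{proof}
Only integral $d$ contribute to $\op(\bZ)$, because $\out$ kills the twisted sectors. For these, $\Gamma_{i,d}$ is $\Gamma(1+\delta_i(p))$ times the value of $\langle\delta_i(p)\rangle_{w_i\cdot d}$ at $z=-1$. On $X$, the reflection formula gives $e^{\pi\ii\epsilon}\prod_i\Gamma(1+w_i\cdot p)=\hat\Gamma_X\Td(E)$. Hence
\[
\op(\bZ)=e^{-t}z^\rho\,\hat\Gamma_X\Td(E)\sum_dq^dz^{-\kappa\cdot d}I_d(-1)=e^{-t}z^\rho\,\hat\Gamma_X\Td(E)\,z^{\mu}I(q,-z)z^{-\mu},
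\]
where the second equality is homogeneity. By Proposition \ref{Aside} and \eqref{ode}, we have $I(q,-z)^*=e^{-\tau/z}P(q,-z)^*L(q,z)$. Put $\alpha'=(\hat\Gamma_X\Td(E))^{-1}\alpha$. Taking adjoints and using Lemma \ref{op}(2), we obtain
\[
\op(\bZ^t)\alpha'=e^{-\tau/z}z^\mu P(q,-z)^*\,y_\alpha(t,z).
\]
By Proposition \ref{Bside}(2), the left side equals $\op(\bZ^te_j^\pm)\alpha'$. It is $\lesssim e^{u_j/z}$ by Lemma \ref{transfer}. Since $P^{-1}$ is polynomial in $z$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{Bside}(3), the spaces $\HH(\A_j^+)$ and $\HH(\A_j^-)$ have the same dimension $n_j$. Let $a_1\le a_2\le\cdots$ be the real parts of the exponents at $t$, with multiplicity. Let $a_1'\le a_2'\le\cdots$ be the numbers $\re(u_j+\tau)$, each repeated $n_j$ times.

Lemma \ref{growth} and Lemma \ref{perron}(1) give $a_i\le a_i'$ on the ray $\arg z=0$, and $a_i\ge a'_i$ on the ray $\arg z=\pi$. So the two lists agree, and counting dimensions gives
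\[
F_a(t,0)=\bigoplus_{\re(u_j+\tau)\le a}\Gamma(\HH(\A_j^+))\qquad(a\in\R).
\]
Thus $(t,0)$ is good. It is separated and $t\in\mathfrak t^\circ$ by our choice, so Proposition \ref{criterion} applies.
\end{proof}

\section{Examples}
We prove Corollary \ref{cor}.

\subsection{Cox rings and weighted complete intersections}
Suppose that the Cox ring of a Fano manifold $X$ is presented by homogeneous generators of non-zero degrees and a homogeneous regular sequence. Let $K$ be the torus with character group $\operatorname{Pic}(X)$, and let $\hX$ be the spectrum of the Cox ring. The Cox ring is a domain, so (a) holds. For any ample class, the semistable locus is the universal torsor of $X$ \cite{ADHL}. Adjunction gives $\kappa=-K_X$, so (b) holds. The Cox ring of a rational projective manifold with a torus action of complexity one is a complete intersection of trinomials \cite{HaS}. This proves (1).

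For (2), take $K=\C^*$ and let $\hX$ be the affine cone. It is a complete intersection, and $\hX\setminus0$ is a $\C^*$-bundle over $X$. Hence (a) and (b) hold. This case contains the theorem of Sanda and Shamoto.

\subsection{Nef complete intersections}
Let $Y$ and $L_j$ be as in (3). We use the Cox presentation $Y=V_\theta/K$, and write $b_i$ for the primitive generators of the rays. Condition (b) holds because $\kappa$ is ample.

\begin{lemma}
Condition {\rm(a)} holds for general equations of degrees $L_j$.
\end{lemma}
\begin{proof}
Let $I$ be a set of rays which does not span a cone. Write $\sum_{i\in I}b_i=\sum_ic_ib_i$, with $c_i\ge0$ supported on a maximal cone. This relation defines a non-zero effective curve class $d$, with $D_i\cdot d=1-c_i$ for $i\in I$ and $D_i\cdot d=-c_i$ otherwise. As $\kappa\cdot d>0$, we have $\sum_jL_j\cdot d<|I|$.

If $L_j\cdot d=0$, the monomial which generates $L_j$ on the chart of this maximal cone involves no $x_i$ with $i\in I$. Hence more than $\ell-|I|$ of the linear systems are free of base points on the torus orbit in $V$ where exactly the $x_i$, $i\in I$, vanish. A general $\hX$ therefore meets this orbit in codimension greater than $\ell$ in $V$.

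So $\hX$ has no component in the unstable locus, and it is the closure of the smooth connected variety $\hX^{ss}$. It is a generically reduced complete intersection, hence reduced.
\end{proof}

Now let $f$ be any transverse section. We have $Z=Z^\circ$. Indeed, a relation $\theta=\sum a_iD_i-\sum a'_jL_j$ with non-negative coefficients shows that $\sum a_iD_i$ is ample, so a $\theta$-semistable point of $U$ projects to a $\theta$-semistable point of $V$.

Condition (a) was used only in Lemma \ref{split} and Proposition \ref{Aside}. Since $Z=Z^\circ$, the former is now just Kn\"orrer periodicity. The identity in the latter is invariant under deformation of $f$, by Lemma \ref{op}(2) and the deformation invariance of Gromov--Witten invariants. It holds for general $f$, and the transverse sections form a connected open set, so it holds for all of them. The argument of \S7 therefore applies, which proves (3). \qed

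\begin{thebibliography}{99}
\bibitem{AL} K. Aleshkin and C.-C. M. Liu. Higgs--Coulomb correspondence and wall-crossing in abelian GLSMs. arXiv:2301.01266.
\bibitem{ADHL} I. Arzhantsev, U. Derenthal, J. Hausen, and A. Laface. \emph{Cox rings}. Cambridge University Press, 2015.
\bibitem{BFK} M. Ballard, D. Favero, and L. Katzarkov. Variation of geometric invariant theory quotients and derived categories. \emph{J. Reine Angew. Math.} 746, 2019.
\bibitem{BFN} D. Ben-Zvi, J. Francis, and D. Nadler. Integral transforms and Drinfeld centers in derived algebraic geometry. \emph{J. Amer. Math. Soc.} 23, 2010.
\bibitem{BL} T. Braden and V. Lunts. Equivariant-constructible Koszul duality for dual toric varieties. \emph{Adv. Math.} 201, 2006.
\bibitem{Br} M. Brion. Equivariant Chow groups for torus actions. \emph{Transform. Groups} 2, 1997.
\bibitem{Chen} Z. Chen. On the exponential type conjecture. arXiv:2409.03922.
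\bibitem{CG} N. Chriss and V. Ginzburg. \emph{Representation theory and complex geometry}. Birkh\"auser, 1997.
\bibitem{CK1} I. Ciocan-Fontanine and B. Kim. Wall-crossing in genus zero quasimap theory and mirror maps. \emph{Algebr. Geom.} 1, 2014.
\bibitem{CK2} I. Ciocan-Fontanine and B. Kim. Big $I$-functions. arXiv:1401.7417.
\bibitem{CKM} I. Ciocan-Fontanine, B. Kim, and D. Maulik. Stable quasimaps to GIT quotients. \emph{J. Geom. Phys.} 75, 2014.
\bibitem{CLR} J. Clingempeel, B. Le Floch, and M. Romo. B-brane transport in anomalous $(2,2)$ models and localization. arXiv:1811.12385.
\bibitem{FZ} B. Fang and P. Zhou. Gamma II for toric varieties from integrals on T-dual branes and homological mirror symmetry. arXiv:1903.05300.
\bibitem{GGI} S. Galkin, V. Golyshev, and H. Iritani. Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures. \emph{Duke Math. J.} 165, 2016.
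\bibitem{GP} T. Graber and R. Pandharipande. Localization of virtual classes. \emph{Invent. Math.} 135, 1999.
\bibitem{HL} D. Halpern-Leistner. The derived category of a GIT quotient. \emph{J. Amer. Math. Soc.} 28, 2015.
\bibitem{HS} D. Halpern-Leistner and I. Shipman. Autoequivalences of derived categories via geometric invariant theory. \emph{Adv. Math.} 303, 2016.
\bibitem{Ha} P. Hartman. \emph{Ordinary differential equations}. Wiley, 1964.
\bibitem{HaS} J. Hausen and H. S\"u\ss. The Cox ring of an algebraic variety with torus action. \emph{Adv. Math.} 225, 2010.
\bibitem{Hi} Y. Hirano. Derived Kn\"orrer periodicity and Orlov's theorem for gauged Landau--Ginzburg models. \emph{Compos. Math.} 153, 2017.
\bibitem{HR} K. Hori and M. Romo. Exact results in two-dimensional $(2,2)$ supersymmetric gauge theories with boundary. arXiv:1308.2438.
\bibitem{HK} X. Hu and H.-Z. Ke. Gamma conjecture II for quadrics. \emph{Math. Ann.} 387, 2023.
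\bibitem{HKLSo} J. Hu, H.-Z. Ke, C. Li, and J. Song. Gamma conjectures for Milnor hypersurfaces. arXiv:2610.31150.
\bibitem{HKLS} J. Hu, H.-Z. Ke, C. Li, and Z. Su. Gamma conjecture II via global Gamma-I. arXiv:2606.07418.
\bibitem{Ir} H. Iritani. Global mirrors and discrepant transformations for toric Deligne--Mumford stacks. \emph{SIGMA} 16, 2020.
\bibitem{Is} M. U. Isik. Equivalence of the derived category of a variety with a singularity category. \emph{Int. Math. Res. Not.}, 2013.
\bibitem{Ka} Y. Kawamata. Derived categories of toric varieties. \emph{Michigan Math. J.} 54, 2006.
\bibitem{Ke} H.-Z. Ke. On Conjecture $\mathcal O$ for projective complete intersections. arXiv:1809.10869.
\bibitem{KL} Y.-H. Kiem and J. Li. Localizing virtual cycles by cosections. \emph{J. Amer. Math. Soc.} 26, 2013.
\bibitem{Ku} A. Kuznetsov. Base change for semiorthogonal decompositions. \emph{Compos. Math.} 147, 2011.
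\bibitem{PV} A. Polishchuk and A. Vaintrob. Matrix factorizations and singularity categories for stacks. \emph{Ann. Inst. Fourier} 61, 2011.
\bibitem{SS} F. Sanda and Y. Shamoto. An analogue of Dubrovin's conjecture. \emph{Ann. Inst. Fourier} 70, 2020; arXiv:1705.05989.
\bibitem{Sh} I. Shipman. A geometric approach to Orlov's theorem. \emph{Compos. Math.} 148, 2012.
\bibitem{Si} B. Siebert. Virtual fundamental classes, global normal cones and Fulton's canonical classes. In \emph{Frobenius manifolds}, Vieweg, 2004.
\bibitem{To} B. To\"en. Th\'eor\`emes de Riemann--Roch pour les champs de Deligne--Mumford. \emph{$K$-Theory} 18, 1999.
\bibitem{Zh} Y. Zhou. Quasimap wall-crossing for GIT quotients. \emph{Invent. Math.} 227, 2022.
\end{thebibliography}
\end{document}
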